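# The Zilber–Pink conjecture for curves in $\mathcal A_g$ with a large field of moduli

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C\subset\mathcal A_g$ be a Hodge generic curve over $\overline{\mathbb Q}$. We prove the Zilber–Pink conjecture for $C$ whenever its field of moduli up to isogeny has a prime of residue degree at least 8. The result holds for every $g$ and all types of special subvariety, with no degeneration hypothesis. For arbitrary $C$, we prove that the unlikely points have bounded local degree at every large prime. For each $g\ge3$, we construct complete curves in $\mathcal A_g$ over $\mathbb Q$ all of whose points are Hodge generic.

## 1. Introduction

Let $g\ge2$, and let $\mathcal A_g$ be the moduli space of principally polarized abelian varieties, of dimension $D=g(g+1)/2$. A point or irreducible curve is *Hodge generic* if it lies in no proper special subvariety. A point is *unlikely* if it lies in a special subvariety of codimension at least 2.

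**Conjecture** (Zilber–Pink for curves [Pi]). *A Hodge generic curve in $\mathcal A_g$ has only finitely many unlikely points.*

For $g\geq 3$, every point that is not Hodge generic is unlikely (Lemma 2.1). The conjecture then implies that all but finitely many of the abelian varieties on the curve are simple.

### Previous results

For curves not defined over $\overline{\mathbb Q}$, the conjecture is due to Barroero–Dill [BD] for $g=2$ and to Klingler–Tayou [KT] in general.

Over $\overline{\mathbb Q}$, Daw–Orr [DO] proved the case $g=2$ for curves with multiplicative degeneration. Recent preprints of OpenAI [OA] remove that hypothesis, and Papas [Pa] proves the analogue for $Y(1)^3$.

For $g\ge3$ over $\overline{\mathbb Q}$, finiteness was known only for particular kinds of unlikely points. These include:

- CM points [Ts2];
- points of bounded degree [CT, EHK];
- simple fibres of Albert type I or II, on curves with multiplicative degeneration [DO];
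- certain other types, under degeneration hypotheses [Ur] or a Lang–Trotter conjecture [DP].

To my knowledge, the conjecture was not known for any Hodge generic curve over $\overline{\mathbb Q}$ with $g\ge3$.

### New results

Call two curves in $\mathcal A_g$ *isogenous* if one is a component of a Hecke translate of the other. For a curve $C$ over $\overline{\mathbb Q}$, let $K_C$ be the fixed field of
$$\{\tau\in\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q):\tau C\text{ is isogenous to }C\}.$$

**Theorem A.** *Let $C\subset\mathcal A_g$ be a Hodge generic curve over $\overline{\mathbb Q}$. If $K_C$ has a prime ideal of residue degree at least 8, then $C$ has only finitely many unlikely points.*

By Chebotarev's theorem, the hypothesis says that some Galois element has a cycle of length at least 8 on the embeddings of $K_C$. It holds if $[K_C:\mathbb Q]$ has a prime factor $\ge11$. It also holds if $K_C$ has degree $d\ge8$ and Galois group $S_d$ or $\mathbb Z/d$. Section 7 gives explicit examples for every $g$.

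**Theorem B.** *Let $C\subset\mathcal A_g$ be any Hodge generic curve over $\overline{\mathbb Q}$. There is a constant $\kappa$ such that the following holds for every sufficiently large prime $p$. For all but finitely many unlikely $x\in C$, every completion of $\mathbb Q(x)$ above $p$ has degree at most $\kappa$ over $\mathbb Q_p$.*

Fix a projective embedding over $\mathbb Q$ of the Satake compactification $\mathcal A_g^*$. Let $P$ be the affine space of $(D-1)$-tuples of forms of given positive degrees, and let $C_b\subset\mathcal A_g^*$ be the zero locus of $b\in P$. Call $b$ *clean* if $C_b$ is a smooth, geometrically connected, projective curve in $\mathcal A_g$ and every complex point of $C_b$ is Hodge generic. Densities below are taken in boxes with respect to a $\mathbb Z$-basis.

**Theorem C.** *Let $g\ge3$.*

1. *If the number field $K$ has a prime of residue degree at least 9, the clean $b$ have density one in $P(O_K)$.*
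2. *For suitable degrees, the clean $b$ have positive lower density in $P(\mathbb Z)$.*

*In particular, $\mathcal A_g$ contains a complete curve over $\mathbb Q$ on which every abelian variety has geometric endomorphism ring $\mathbb Z$.*

I do not prove the conjecture for every curve. For an arbitrary curve over $\mathbb Q$, I obtain only Theorem B.

### Method

The argument is loosely analogous to an idea of Tsimerman [Ts1]. He studies abelian varieties isogenous to $A\times A'$, where $A$ is given and nothing controls the height of $A'$. He avoids height bounds by making the Galois action on $A$ too large for $A'$ to absorb, which is possible when $\dim A>\dim A'$. The resulting conjugates are then played against the Ax–Schanuel theorem.

Here the given object is the curve, and the uncontrolled object is a special subvariety of codimension $c\ge2$. In period coordinates, the latter moves in a family of dimension at most $4c$. Each conjugate of the curve adds one parameter and imposes $c$ conditions. The inequality $8(c-1)\ge4c$ plays the role of $\dim A>\dim A'$.

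Crystalline Frobenius places the conjugates in one period space, and Noetherianity of affinoid algebras replaces point counting. For this we must keep unlikely points away from the edges of residue discs, which we do with a Wronskian estimate (§4).

The use of primes of large residue degree is inspired by Lawrence–Venkatesh [LV]. Treating ramification separately follows Coleman [Co] and Buium [Bu]. Dogra–Pandit [DoP] and Dogra–Saha [DoS] have developed that approach for subvarieties of abelian varieties. The height arguments of [OA, Pa] also pair a point with a Frobenius conjugate. The $p$-adic avoidance in §6 is in the spirit of Maulik–Poonen [MaP].

## 2. Linear algebra

Let $V$ be a complex symplectic space of dimension $2g$. Put $\mathfrak g=\mathfrak{sp}(V)$, and let $\mathcal L$ be the Lagrangian Grassmannian, of dimension $D$. An *involution* is an element $h\in\mathfrak g$ with $h^2=1$. Its two eigenspaces are Lagrangian. For an involution $h$ in a subalgebra $\mathfrak h$, let $c(h)$ be the dimension of the $(-2)$-eigenspace of $\operatorname{ad}h$ on $\mathfrak g/\mathfrak h$.

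For a principally polarized $A$ and $V=H^1(A,\mathbb C)$, let $\mathfrak h_A$ be the complexified Lie algebra of the Hodge group. It is reductive, and it is the annihilator in $\mathfrak g$ of the Hodge classes in the spaces $V^{\otimes i}\otimes (V^\vee)^{\otimes i}$. It is generated by the $\operatorname{Aut}(\mathbb C)$-conjugates of the involution $h_A$ that equals $1$ on $H^{1,0}$ and $-1$ on $H^{0,1}$. The smallest special subvariety containing $A$ has codimension $c(h_A)$.

A *Hodge algebra* is a subalgebra corresponding to some $\mathfrak h_A$ under a symplectic isomorphism.

**Lemma 2.1.**

1. *Hodge algebras form finitely many conjugacy classes.*
2. *$\dim(\mathfrak g/\mathfrak h_A)\le4c(h_A)$.*
3. *If $g\ge3$ and $\mathfrak h_A\ne\mathfrak g$, then $c(h_A)\ge2$.*

*Proof.* (1) A Hodge algebra $\mathfrak h$ is spanned by its derived algebra $\mathfrak h'$ and by involutions. Semisimple subalgebras form finitely many conjugacy classes, so we may fix $\mathfrak h'$. Fix Cartan subalgebras $\mathfrak t$ of $\mathfrak h'$ and $\mathfrak a$ of its centralizer. After conjugation, the centre of $\mathfrak h$ lies in $\mathfrak a$. Each involution of $\mathfrak h$ can then be conjugated into $\mathfrak t+\mathfrak a$ without changing it modulo $\mathfrak h'$. The toral algebra $\mathfrak t+\mathfrak a$ contains only finitely many involutions.

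(2) Conjugation by the Weil operator is a Cartan involution $\theta$ of the real forms of $\mathfrak g$ and $\mathfrak h_A$. Its trace on $\mathfrak g$ is $g^2-g(g+1)=-g$. By the Iwasawa decomposition, its trace on $\mathfrak h_A$ is at least minus the real rank, hence at least $-g$. So its trace on $\mathfrak g/\mathfrak h_A$ is at most $0$. Its $(-1)$-eigenspace there has dimension $2c(h_A)$, and the claim follows.

(3) Otherwise (2) shows that the orthogonal complement of $\mathfrak h_A$ for the trace form has dimension at most 4. The action of $\mathfrak h_A$ on this complement is orthogonal. It is faithful, since its kernel is an ideal of $\mathfrak g$. Thus $\dim\mathfrak g\le6+4$, which forces $g\le2$. ∎

For a Hodge algebra $\mathfrak h$, put $c_0=\max(2,\frac14\dim\mathfrak g/\mathfrak h)$ and
$$Z(\mathfrak h)=\{\ker(h-1):h\in\mathfrak h\text{ an involution with }c(h)\ge c_0\}\subset\mathcal L .$$
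The involutions of $\mathfrak h$ form finitely many orbits under its connected group. The orbit of $\ker(h-1)$ is a flag variety of codimension $c(h)$ in $\mathcal L$. So $Z(\mathfrak h)$ is closed, of codimension at least $c_0$. Its formation commutes with symplectic similitudes, including semilinear ones. By Lemma 2.1(2),
$$A\text{ unlikely}\ \Longrightarrow\ H^{1,0}(A)\in Z(\mathfrak h_A).\tag{2.1}$$

For $m\ge4$, let $Y_m\subset\mathcal L^m$ be the Zariski closure of the union of all the $Z(\mathfrak h)^m$. It is invariant under $\mathrm{GSp}(V)$. Each of the finitely many conjugacy classes contributes a set of codimension at least $mc_0-\dim\mathfrak g/\mathfrak h\ge(m-4)c_0$. Hence
$$\operatorname{codim}Y_8\ge8,\qquad\operatorname{codim}Y_9\ge10.\tag{2.2}$$

For $n\geq1$, let $\Gamma(V)\subset(\bigwedge^gV)^{\otimes n}$ be the span of the lines $(\bigwedge^gF)^{\otimes n}$ with $F\in\mathcal L$. It is an irreducible representation of $\mathrm{Sp}(V)$. Let $J(\mathfrak h)\subset\Gamma(V)$ be the span of the lines with $F\in Z(\mathfrak h)$.

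The dimensions $R=\dim\Gamma(V)$ and $k=\dim J(\mathfrak h)$ are the Hilbert functions of $\mathcal L$ and $Z(\mathfrak h)$. So $R\gg n^D$ and $k\ll n^{D-2}$, uniformly in $\mathfrak h$. We fix $n$, depending only on $g$, so that
$$R-k\ge2gnk+2\quad\text{for every Hodge algebra }\mathfrak h.\tag{2.3}$$
Using the saturated lattice in $(\bigwedge^g\mathbb Z^{2g})^{\otimes n}$, we can apply $\Gamma$ to symplectic bundles over any base.

## 3. The $p$-adic setting

### Good primes

Let $X^\circ$ be a smooth curve over a number field $K$, not necessarily geometrically connected. Suppose it carries a principally polarized abelian scheme with full level 3 structure. Let $X$ be its smooth completion, and call the added points cusps. The local monodromies are unipotent. Let $\mathcal H$ be the canonical extension of $H^1_{\rm dR}$ to $X$, with its symplectic form, Hodge subbundle $\mathrm{Fil}$ and logarithmic connection $\nabla$.

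Take local generators $e$ of $(\bigwedge^g\mathrm{Fil})^{\otimes n}\subset\Gamma(\mathcal H)$ and $\partial$ of the logarithmic tangent bundle. The Wronskian
$$\Delta=e\wedge\nabla_\partial e\wedge\dots\wedge\nabla_\partial^{R-1}e$$
defines a global section of a line bundle on $X$.

Call a prime $\mathfrak p\nmid6$ of $K$, unramified over $p$, *good* if the following hold over $O_{\mathfrak p}$.

- $X$ has a smooth projective model in which the cusps form an étale divisor.
- The family extends to a semi-abelian scheme, principally polarized abelian away from the cusps.
- $\mathcal H$ extends with all its structures, and equals $H^1_{\rm dR}$ away from the cusps.
- $\Delta$ has only finitely many zeros on the special fibre.

Suppose each geometric component of $X^\circ$ dominates a Hodge generic curve. Then its monodromy is Zariski dense in $\mathrm{Sp}_{2g}$ [An]. So $\Gamma(\mathcal H)$ is an irreducible connection on each component, and $\Delta\ne0$ there. In this case all but finitely many primes are good.

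Fix a good $\mathfrak p$ and **regard $X$ as a scheme over $\mathbb Z_p$**. Thus $X(\mathbb C_p)$ includes the Frobenius conjugates of the original curve. Fix a field isomorphism $\mathbb C\cong\mathbb C_p$, and normalize $v(p)=1$. Put $W=W(\overline{\mathbb F}_p)$ and $K_0=W[1/p]$, with Frobenius $\sigma$.

Special subvarieties are defined over $\overline{\mathbb Q}$ and are permuted by Galois. We consider only algebraic unlikely points; on a Hodge generic curve there are no others.

### Residue discs

For $z\in X(\overline{\mathbb F}_p)$, write the completed local ring of $X_W$ as $W[[t]]$. If $z$ is a cusp, let $t=0$ be the cuspidal section. Let $\mathcal O\subset K_0[[t]]$ be the ring of series converging on the open unit disc. Put $\partial=t\,d/dt$, and let $\varphi$ act by $\sigma$ on coefficients and by $t\mapsto t^p$.

Put $M=\mathcal H\otimes W[[t]]$ and $H_z=(M/tM)[1/p]$. Let $N_z$ be the residue of $\nabla$, which is nilpotent, and zero away from the cusps. We use two known facts.

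**(P1)** $M$ has a horizontal $\varphi$-semilinear Frobenius $\Phi$, which is a similitude with multiplier $p$. It induces $\Phi_z$ on $H_z$, with $N_z\Phi_z=p\Phi_zN_z$. There is a unique isomorphism $\beta:H_z\otimes\mathcal O\to M\otimes\mathcal O$ that is the identity modulo $t$ and carries $\partial+N_z$ to $\nabla_\partial$. It is symplectic and carries $\Phi_z\otimes\varphi$ to $\Phi$.

**(P2)** Let $x$ be an algebraic point of $X^\circ$ in this disc, and let $\beta_x$ be the value of $\beta$ at $x$. Under $\beta_x$, the de Rham realizations of the weight zero Hodge tensors of $A_x$ correspond to $K_0$-rational tensors on $H_z$ that are fixed by $\Phi_z$ and killed by $N_z$.

Fact (P1) is logarithmic Dieudonné theory together with Dwork's trick [MP, §§1.3–1.4]. At a cusp, the Dieudonné lattice equals $M$: both are free, and they agree off $t=0$ and, as canonical extensions, at the generic point of $t=0$.

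For (P2), Hodge tensors are Galois invariant over a finite extension [De]. Their étale and de Rham realizations correspond under the $p$-adic comparison, by Blasius and Wintenberger [Bl]. Away from the cusps, $H_z$ is the crystalline cohomology of $A_z$ and $\beta_x$ is the Berthelot–Ogus isomorphism [BO], so the crystalline comparison theorem applies. At a cusp one uses the semistable comparison [MP, §1.4, especially Proposition 1.4.10]. The choices involved there only rescale $N_z$ and change $\beta_x$ by a factor $\exp(cN_z)$, which does not affect (P2).

For unlikely $x$, put $\mathfrak h_x=\beta_x^{-1}\mathfrak h_{A_x}\beta_x$ and $F_x=\beta_x^{-1}\mathrm{Fil}_x$. By (P2) and (2.1),
$$\mathfrak h_x\text{ is defined over }K_0,\text{ is }\Phi_z\text{-stable, and contains }N_z;\qquad F_x\in Z(\mathfrak h_x).\tag{3.1}$$

Say that $w\in\operatorname{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$ has *degree* $d\ge0$ if it acts on $K_0$ as $\sigma^d$. Using the conjugate parameter at $wz$, we have $H_{wz}=K_0\otimes_{\sigma^d}H_z$. So $\Phi_z^d$ gives a linear similitude $\Psi_d:H_{wz}\to H_z$.

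The semilinear similitude $\Phi_z^d\otimes w$ normalizes $\mathfrak h_x$. Therefore
$$\Psi_dF_{wx}=(\Phi_z^d\otimes w)F_x\in Z(\mathfrak h_x).\tag{3.2}$$

### Tubes

Away from the cusps, (3.2) varies analytically across residue discs. Let $U$ be a smooth affine $\mathbb Z_p$-scheme of any dimension, with étale coordinates $u$ and a principally polarized abelian scheme. Let $\phi$ be the Frobenius lift on its $p$-adic completion with $\phi^*u=u^p$. Fix a rational $\varepsilon\in(0,1]$ and degrees $d_1,\dots,d_m$.

Let $B$ be the affinoid of tuples $(x,\delta_1,\dots,\delta_m)$ with $x\in U(O_{\mathbb C_p})$ and $v(\delta_i)\ge\varepsilon$. Let $x_i$ be the point in the residue disc of $\phi^{d_i}(x)$ with coordinates $u(x)^{p^{d_i}}+\delta_i$.

Parallel transport from $x_i$ to $\phi^{d_i}(x)$ is analytic on $B$, because $H^1_{\rm dR}$ is a convergent $F$-isocrystal [Og]. Composing it with Frobenius gives horizontal analytic similitudes
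$$\Theta_i:x_i^*\mathcal H\to x^*\mathcal H,$$
equal at each point to $\beta_x\Psi_{d_i}\beta_{x_i}^{-1}$. Define the closed analytic subset
$$\mathcal S=\{(\Theta_i\mathrm{Fil}_{x_i})_i\in Y_m\}\subset B.$$

**Lemma 3.1.** *Suppose $x\in U(O_{\mathbb C_p})$ is unlikely and congruent modulo $p^\varepsilon$ to a point of $U(W)$. If $w_i$ has degree $d_i$, there is a point of $\mathcal S$ over $x$ with $x_i=w_ix$ for all $i$.*

*Proof.* The points $w_ix$ and $\phi^{d_i}(x)$ have the same reduction. The congruence gives $u(w_ix)\equiv u(x)^{p^{d_i}}\pmod{p^\varepsilon}$, so we get a point of $B$. It lies in $\mathcal S$ by (3.2). ∎

## 4. Unlikely points are close to unramified points

**Lemma 4.1.** *Let $E$ be a field with a real valuation $v$ and a derivation $\partial$ satisfying $v(\partial f)\ge v(f)$. Let $\nabla$ be a $\partial$-connection on $E^R$ preserving $O_E^R$. Let $e_0\in O_E^R$, put $e_i=\nabla^ie_0$, and suppose $\delta=v(e_0\wedge\dots\wedge e_{R-1})$ is finite. If $J$ is a $\nabla$-stable subspace of dimension $k$ and $j$ spans $\bigwedge^kJ$, then*
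$$v(j\wedge e_0\wedge\dots\wedge e_{R-k-1})\le v(j)+(R+2)^R\delta .$$

*Proof.* Give $Q=E^R/J$ the valuation defined by the quotient lattice. Then $\nabla$ does not decrease valuations on $Q$. Write $\bar e_i$ for the image of $e_i$, and put $\eta_i=v(\bar e_0\wedge\dots\wedge\bar e_{i-1})\geq0$, with $\eta_0=0$. We must bound $\eta_{R-k}$.

Suppose that $i<R-k$ and $\eta_i$ is finite. Let $d(y)$ be the valuation of the image of $y$ in the nonzero space $Q/\langle\bar e_0,\dots,\bar e_{i-1}\rangle$. Then $\eta_{i+1}=\eta_i+d(\bar e_i)$. Write
$$\bar e_i=\sum_{l<i}c_l\bar e_l+y,\qquad v(y)=d(\bar e_i).$$
Cramer's rule gives $v(c_l)\ge-\eta_i$. Applying $\nabla^m$ shows that $\bar e_{i+m}-\nabla^my$ is a combination of the $\bar e_l$ with $l<i+m$, with coefficients of valuation at least $-\eta_i$. By induction on $m$,
$$d(\bar e_{i+m})\ge d(\bar e_i)-m\eta_i .$$

The lattice spanned by $e_0,\dots,e_{R-1}$ contains $fO_E^R$ for some $f$ with $v(f)=\delta$. So $d(\bar e_l)\le\delta$ for some $l$ with $i\le l<R$. Hence $d(\bar e_i)\le\delta+R\eta_i$, and $\eta_{i+1}\le(R+1)\eta_i+\delta$. The lemma follows by induction on $i$. ∎

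On every residue disc, $\Delta$ computed with $\partial=t\,d/dt$ is an element of $W[[t]]$. Its reduction modulo $p$ has order at most $\mu$, where $\mu$ is $R^2$ plus the largest order of vanishing of $\Delta$ on the special fibre. Put
$$\varepsilon=\frac1{(R+2)^R\mu}.$$
This number depends only on the family over the special fibre.

**Proposition 4.2.** *Every unlikely point $x$ satisfies $v(t(x))\ge\varepsilon$, where $t$ is the parameter on its residue disc.*

*Proof.* Put $a=t(x)$ and $r=v(a)>0$. We may assume $a\ne0$. For $\rho>0$, let
$$v_\rho\Big(\sum f_it^i\Big)=\min_i\,(v(f_i)+i\rho)$$
be the Gauss valuation on $\mathcal O$. Extend it to vectors using $W[[t]]$-bases.

By (3.1), $J(\mathfrak h_x)$ descends to a subspace $J_0\subset\Gamma(H_z)$ that is stable under $\Phi_z$ and $N_z$. Put $k=\dim J_0$ and $q=R-k$. Then $J=\beta(J_0\otimes\mathcal O)$ is a $\nabla$-stable direct summand of $\Gamma(M)\otimes\mathcal O$.

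Let $j$ be the image under $\beta$ of a generator of $\bigwedge^kJ_0$. Let $e_0$ generate $(\bigwedge^g\mathrm{Fil})^{\otimes n}$ over $W[[t]]$, and put $e_i=\nabla_\partial^ie_0$. We estimate
$$G=j\wedge e_0\wedge\dots\wedge e_{q-1}\in\mathcal O$$
in two ways.

*Growth.* We have $\Phi j=\lambda j$ for some $\lambda\in K_0^\times$. Since $p\Phi_z^{-1}$ preserves $M/tM$, we have $v(\lambda)\le gnk$. Since $\Phi$ has an integral matrix and $v_{r/p}(\varphi f)=v_r(f)$, it follows that
$$v_r(j)\le v_{r/p}(\Phi j)\le v_{r/p}(j)+gnk .$$
The $e_i$ are integral, so $v_{r/p}(G)\ge v_{r/p}(j)$.

Apply Lemma 4.1 to $(\operatorname{Frac}\mathcal O,v_r)$, where $\delta=v_r(\Delta)\le\mu r$. It gives $G\ne0$ and $v_r(G)\le v_r(j)+r/\varepsilon$. Together these inequalities yield
$$v_r(G)-v_{r/p}(G)\le gnk+r/\varepsilon.\tag{4.1}$$

*Zeros.* Since $F_x\in Z(\mathfrak h_x)$, the image of $e_0$ in the quotient by $J$ vanishes at $t=a$. Multiplying a section by $t-a$ multiplies its $q$-fold Wronskian by $(t-a)^q$. So $G$ vanishes to order at least $q$ at $a$.

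As $G$ has coefficients in $K_0$, the same holds at all $d=[K_0(a):K_0]$ conjugates of $a$. The norm of $a$ has positive integral valuation, so $dr\ge1$. The Newton polygon of $G$ now gives
$$v_r(G)-v_{r/p}(G)\ge qd\,(r-r/p)\ge q/2.\tag{4.2}$$

By (2.3), $q/2\ge gnk+1$. Comparing (4.1) and (4.2) gives $r\ge\varepsilon$. ∎

## 5. Proofs of Theorems A and B

Let $C$ be a closed Hodge generic curve, defined over a Galois number field $K$. Let $X^\circ$ be the normalization of its preimage in the moduli space with level 3 structure.

Consider the geometric components of $X^\circ$ and of all its conjugates. A *Hecke curve* is an irreducible closed curve in a product of two such components whose image in $\mathcal A_g^2$ lies in a Hecke correspondence. Both its projections are nonconstant.

Write $x\approx x'$ if $(x,x')$ lies on a Hecke curve. Hecke curves can be transposed, composed and conjugated, so $\approx$ is a Galois invariant equivalence relation. Equivalent points lie over isogenous conjugates of $C$.

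**Lemma 5.1.** *The equivalence classes have size bounded by a constant $\kappa_0$.*

*Proof.* It suffices to show that there are finitely many Hecke curves. Let $C_1,C_2$ be conjugates of $C$. Choose irreducible analytic components $\widetilde C_1,\widetilde C_2$ of their preimages in Siegel space. Let $\Lambda$ and $\Lambda_0$ be the stabilizers of $\widetilde C_1$ in $\mathrm{Sp}_{2g}(\mathbb R)/\pm1$ and $\mathrm{Sp}_{2g}(\mathbb Z)/\pm1$.

The group $\Lambda_0$ contains the monodromy group, so it is Zariski dense. The Lie algebra of the closed group $\Lambda$ is therefore an ideal. It is proper because $D>1$, so $\Lambda$ is discrete.

Thus $\Lambda$ acts properly discontinuously on the normalization of $\widetilde C_1$, a hyperbolic Riemann surface. The quotient by $\Lambda_0$ is an algebraic curve and has finite area. Hence $[\Lambda:\Lambda_0]$ is finite.

An irreducible curve in $C_1\times C_2$ contained in a Hecke correspondence is the image of the graph of some $\gamma$ with $\gamma\widetilde C_1=\widetilde C_2$. These $\gamma$ lie in one coset of $\Lambda$, and the curve depends only on $\gamma\Lambda_0$. So there are finitely many such curves. ∎

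We use the Ax–Schanuel theorem of Mok–Pila–Tsimerman [MPT, Theorem 1.1] in the following form. Let $T\subset\mathcal L^m\times\mathcal A_g^m$ be algebraic, and let $\mathcal U$ be an irreducible analytic germ in the intersection of $T$ with the graph of the uniformization. If $\dim T<\dim\mathcal U+mD$, then the image of $\mathcal U$ lies in a proper weakly special subvariety of $\mathcal A_g^m$.

**Lemma 5.2.** *Let $x_1,\dots,x_8$ be nonconstant $\mathbb C[[y_1,\dots,y_s]]$-points of the components above. Let $\Pi_i$ be local period maps to $\mathcal L$ at their centres, and let $\gamma_i\in\mathrm{GSp}_{2g}(\mathbb C)$. If $(\gamma_i\Pi_i(x_i))_i\in Y_8$, then $(x_i,x_j)$ lies on a Hecke curve for some $i\ne j$.*

*Proof.* The convergent power series vanishing on $(x_1,\dots,x_8)$ form a prime ideal. This ideal defines an irreducible analytic germ $\mathcal U$ on which the relation holds and no coordinate is constant. Let $C_i$ be the conjugate of $C$ under $x_i$. By (2.2), the variety
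$$T=(\gamma_1,\dots,\gamma_8)^{-1}Y_8\times\prod C_i$$
has dimension at most $8D$. So $\mathcal U$ maps into a proper weakly special subvariety.

That subvariety is the image of an orbit $G'(\mathbb R)^+\xi$, where $G'\subsetneq\mathrm{Sp}_{2g}^8$ is a connected semisimple $\mathbb Q$-group normalized by the Mumford–Tate group of $\xi$ [Mo]. Take $\xi$ over a very general point of $\mathcal U$, so that each $\xi_i$ is Hodge generic. Each projection of $G'$ is then normal in $\mathrm{Sp}_{2g}$ and nontrivial, hence surjective.

By Goursat's lemma, the projection of $\operatorname{Lie}G'$ to some pair of factors $(i,j)$ is the graph of an automorphism of $\mathfrak{sp}_{2g,\mathbb Q}$. This automorphism is conjugation by some $\gamma\in\mathrm{GSp}_{2g}(\mathbb Q)$. Since the Hodge cocharacter normalizes $G'$, we have $\xi_j=\gamma\xi_i$, and the same relation holds on the whole orbit. So the $(i,j)$-projection of $\mathcal U$ lies in a Hecke correspondence, and hence on a Hecke curve. ∎

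**Proposition 5.3.** *Let $\mathfrak p$ be good. For all but finitely many unlikely $x\in X^\circ(\mathbb C_p)$, the orbit of $x$ under $\operatorname{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$ meets at most seven equivalence classes.*

*Proof.* Suppose the orbit meets at least eight classes. The inertia orbits on these classes are permuted cyclically by Frobenius. So there are $w_1,\dots,w_8$, of degrees $d_i\in\{0,\dots,7\}$, such that the points $w_ix$ are pairwise inequivalent. We place this tuple in one of finitely many affinoids $\mathcal S$.

*Away from the cusps.* Cover the complement of the cusps by finitely many charts $U$ as in §3. By Proposition 4.2 and Lemma 3.1, the tuple comes from a point of the set $\mathcal S$ attached to some $U$ and to $(d_i)$.

*At a cusp $z$.* Let $t_i$ be the conjugate parameter at $w_iz$, which depends only on $z$ and $d_i$. In the polydisc of tuples $(x_i)$ with $v(t_i(x_i))\ge\varepsilon$, define $\mathcal S$ by the condition
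$$\big(\exp(c_iN_z)\,\Psi_{d_i}\,\beta_{x_i}^{-1}\mathrm{Fil}_{x_i}\big)_i\in Y_8\quad\text{for all }(c_i)\in\mathbb C_p^8.\tag{5.1}$$
The equations are polynomial in the $c_i$, so $\mathcal S$ is closed analytic. It contains our tuple by Proposition 4.2, by (3.2), and because $N_z\in\mathfrak h_x$.

Each $\mathcal S$ has finitely many irreducible components, since affinoid algebras are Noetherian. Let $\mathcal S'$ be a reduced component on which no $x_i$ is constant. Choose a smooth point $s_0\in\mathcal S'$, with all $t_i(s_0)\ne0$ in the cusp case. The coordinate ring of $\mathcal S'$ embeds in its completed local ring $\mathbb C_p[[y]]$ at $s_0$. We check that Lemma 5.2 applies to the resulting formal points $x_i$.

Away from the cusps, choose a formal horizontal symplectic frame of $x^*\mathcal H$. Through $\Theta_i$, it gives a horizontal frame of $x_i^*\mathcal H$. Under $\mathbb C_p\cong\mathbb C$, this differs from a Betti frame by a constant similitude. So the equations of $\mathcal S$ have the form required in Lemma 5.2.

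At a cusp, put $l_i=\log(t_i/t_i(s_0))\in\mathbb C_p[[y]]$. Then $\beta_{x_i}\exp(-l_iN_{w_iz})$ is a horizontal frame. Condition (5.1) is a polynomial identity in the $c_i$, so we may substitute $c_i=p^{-d_i}l_i$. Since $N_z\Psi_{d_i}=p^{d_i}\Psi_{d_i}N_{w_iz}$, we again obtain the required form.

By Lemma 5.2, some pair $(x_i,x_j)$ maps the formal neighbourhood of $s_0$ into a Hecke curve. It therefore maps all of $\mathcal S'$ into the closure of that curve. So our pairwise inequivalent tuple does not come from $\mathcal S'$.

The tuple must then come from one of the finitely many components on which some $x_i$ is constant. Thus some conjugate of $x$ lies in a fixed finite set. ∎

**Proof of Theorem A.** By hypothesis there is a $\tau$ such that $C,\tau C,\dots,\tau^7C$ are pairwise non-isogenous. By Chebotarev's theorem, choose a good $\mathfrak p$ with Frobenius $\tau|_K$. Choose $\mathbb C\cong\mathbb C_p$ inducing $\mathfrak p$ on $K$, and let $w$ have degree 1.

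If $x$ is an unlikely point over $C$, then $w^ix$ lies over $\tau^iC$. So $x,wx,\dots,w^7x$ are pairwise inequivalent. By Proposition 5.3, there are only finitely many such $x$. ∎

**Proof of Theorem B.** For large $p$, every $\mathfrak p\mid p$ is good. Lift an unlikely point of $C$ to $X^\circ$ and embed it in $\mathbb C_p$ in any way. By Proposition 5.3 and Lemma 5.1, outside a finite set the resulting point has a local Galois orbit of size at most $7\kappa_0$. Only finitely many algebraic points have a conjugate in that finite set. Take $\kappa=7\kappa_0$. ∎

## 6. Proof of Theorem C

**Lemma 6.1.** *Let $I$ be an affinoid over $\mathbb C_p$ of dimension less than $s$, and let $f:I\to\mathbb A^s$ be analytic. Then $f(I)\cap\mathbb Z_p^s$ is closed and has measure zero.*

*Proof.* If $y\notin f(I)$, the functions $f_i-y_i$ generate the unit ideal. So $\max_i|f_i-y_i|$ has a positive lower bound on $I$. This proves closedness.

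For the measure, Noetherian induction reduces us to the open part of a reduced component where it is smooth and $df$ has maximal rank. By the constant rank theorem, each point there has a neighbourhood that maps into an analytic hypersurface of a small polydisc. Such a hypersurface meets $\mathbb Z_p^s$ in a null set. Since $\mathbb C_p$ has a countable dense subset, countably many neighbourhoods suffice. ∎

Let $g\ge3$. Let $\mathcal A^\natural\subset\mathcal A_g$ be the smooth open locus where the automorphism group is $\pm1$, and let $S\to\mathcal A^\natural$ be its finite étale level 3 cover. By Lemma 2.1(3), the complement of $\mathcal A^\natural$ in $\mathcal A_g^*$ has codimension at least 2. Spread these objects out. We use only primes large enough that these properties, and the geometric irreducibility of $\mathcal A_g^*$, persist.

Call a field-valued point $b$ of $P$ *admissible* if:

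- $C_b$ is a transversal intersection contained in $\mathcal A^\natural$;
- $\Delta$ has finitely many zeros on the preimage $X_b\subset S$ of $C_b$.

Such a $C_b$ is geometrically connected, by the connectedness theorem for hypersurface sections.

Admissibility is a constructible condition. It holds generically in characteristic zero, by Bertini's theorem and because the generic $C_b$ is Hodge generic. So for large $p$, it holds for a proportion $1-O(1/p)$ of $P(\mathbb F_{p^f})$.

**Proposition 6.2.** *Let $\mathfrak p$ be an unramified prime of $K$ of residue degree $f$, over a large $p$. Let $\bar b\in P(O_K/\mathfrak p)$ be admissible. Suppose that either*

- *$f\ge9$; or*
- *$f=1$, all the forms have degree at least 8, and $C_{\bar b}(\mathbb F_{p^j})=\emptyset$ for $1\leq j\le8$.*

*Then the residue class of $\bar b$ in $P(O_{\mathfrak p})$ has a closed null subset outside which every $b\in P(O_K)$ in the class is clean.*

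*Proof.* Let $b\in P(O_K)$ reduce to $\bar b$. Then $C_b$ is smooth and projective over $O_{\mathfrak p}$ and lies in $\mathcal A^\natural$. The prime $\mathfrak p$ is good for $X_b$, and Proposition 4.2 applies with an $\varepsilon$ depending only on $\bar b$.

Cover $S$ by finitely many charts. On each, form the tube $B$ of §3 with points $x_0,\dots,x_8$ of degrees $0,\dots,8$, and impose $\delta_0=0$. Then $B$ is an open affinoid in $S^9$. Kodaira–Spencer is an isomorphism on $S$. So in a formal horizontal frame, the map $(\Theta_i\mathrm{Fil}_{x_i})_i$ to $\mathcal L^9$ is étale at every point. By (2.2), $\dim\mathcal S\le9D-10$.

Fix a lift $b^\circ$ of $\bar b$, and put
$$\mathcal T=\prod_{j\in\mathbb Z/f}\big(\sigma^jb^\circ+pP(O_{\mathbb C_p})\big).$$
In suitable affine coordinates on this polydisc, the map $b\mapsto(\sigma^jb)_j$ identifies the residue class of $\bar b$ with $\mathbb Z_p^{\dim\mathcal T}$. Define $I\subset\mathcal S\times\mathcal T$ by requiring that $x_i$ lie over $C_{b_{i\bmod f}}$ for $0\le i\le8$.

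On each nonempty fibre over $\mathcal S$, these are $9(D-1)$ independent linear conditions. This is clear if $f\ge9$. If $f=1$, the nine points reduce to successive Frobenius iterates of a point of $C_{\bar b}$. They are therefore distinct, and forms of degree at least 8 separate them. Hence
$$\dim I\le(9D-10)+\dim\mathcal T-9(D-1)<\dim\mathcal T .$$

If $b$ is not clean, then $C_b$ meets a proper special subvariety, and it does so in an algebraic point. So $X_b$ has an unlikely point $x$. Let $w$ have degree 1. By Proposition 4.2 and Lemma 3.1, $((w^ix)_i,(\sigma^jb)_j)$ lies in one of the finitely many sets $I$. Now apply Lemma 6.1 to the projections $I\to\mathcal T$. ∎

A closed null set is covered by finitely many congruence classes of arbitrarily small total measure. So it contains a density zero set of integral points.

For part (1) of Theorem C, Chebotarev's theorem gives arbitrarily large $p$ with a prime $\mathfrak p$ of degree $f\ge9$. The clean $b$ therefore have lower density at least $1-O(1/p)$. Letting $p\to\infty$ proves (1).

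For part (2), it suffices to find one $\bar b$ as in the second case of Proposition 6.2. We use Poonen's Bertini theorem [Po, Theorem 1.2]. Over a finite field, it gives forms of every large degree that have a prescribed restriction to a finite subscheme and cut a given smooth quasi-projective scheme transversally away from that subscheme.

Start with any admissible $b'=(f'_1,\dots,f'_{D-1})$ over $\mathbb F_p$, for some large $p$. Choose a closed point $z\in C_{b'}$ of degree at least 9 above which $\Delta$ does not vanish. Choose $f_1,\dots,f_{D-1}$ successively, of degree at least 8, such that each $f_i$:

- generates the same ideal as $f'_i$ on the $R$-th infinitesimal neighbourhood of $z$;
- is nonzero at every closed point of $\mathcal A^\natural$ of degree at most 8;
- is nonzero at a chosen point of each component of $(\mathcal A_g^*\setminus\mathcal A^\natural)\cap\{f_1=\dots=f_{i-1}=0\}$;
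- cuts $\mathcal A^\natural\cap\{f_1=\dots=f_{i-1}=0\}$ transversally.

The resulting curve is smooth and connected, lies in $\mathcal A^\natural$, and has no points of degree at most 8. It has the same $R$-jet at $z$ as $C_{b'}$, so $\Delta$ is nonzero above $z$. Every component of its preimage in $S$ has a point above $z$. Thus $\bar b=(f_i)$ is admissible, and (2) follows. ∎

## 7. An explicit family

Let $g\ge3$, let $\ell>(2g)^{10}$ be prime, and let $\alpha$ be a root of $u^{11}-u-\ell$. Put
$$f_\alpha(u)=u(u-\alpha)\prod_{i=2}^{2g-1}(u-i).$$

**Corollary 7.1.** *For all but finitely many $t\in\mathbb C$, the Jacobian of $y^2=(u-t)f_\alpha(u)$ is Hodge generic. In particular it is simple, with endomorphism ring $\mathbb Z$.*

*Proof.* The family has Zariski dense monodromy [KS, Theorem 10.1.16], so it defines a Hodge generic curve $C_\alpha$. The boundary points of $C_\alpha$ are the Jacobians of $y^2=f_\alpha(u)$ and of $y^2=f_\alpha(u)/(u-a)$, for the roots $a$ of $f_\alpha$. Isogenous curves have the same boundary points up to isogeny, since isogenies extend to semi-abelian models.

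Fix a place of $\overline{\mathbb Q}$ above $\ell$. One conjugate of $\alpha$ reduces to $0$. For this conjugate, $y^2=f_\alpha(u)$ has irreducible nodal reduction, so its Jacobian does not have potentially good reduction.

The other conjugates reduce to tenth roots of unity. These differ from $0,2,\dots,2g-1$ by the choice of $\ell$. For these conjugates, all the boundary points have good reduction.

So the conjugates of $C_\alpha$ are not all isogenous, and $K_{C_\alpha}\neq\mathbb Q$. The polynomial $u^{11}-u-\ell$ is irreducible modulo 11. Hence $\mathbb Q(\alpha)$ has degree 11, equals $K_{C_\alpha}$, and has a prime of residue degree 11. Apply Theorem A and Lemma 2.1(3). ∎
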